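\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\1}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\centerline{\huge The Kolmogorov--Zakharov spectrum of a}
\vskip 0.3cm
\centerline{\huge forced three waves kinetic equation.}
\vskip 0.8cm

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract}: The isotropic three waves kinetic equation for the excitations of a condensed Bose gas is considered with a source at low energies and a damping at high energies. Every weak solution is proved to develop the Kolmogorov--Zakharov spectrum $|p|^{-3}$, with an explicit constant, throughout the inertial range. No smallness or regularity of the initial data is assumed. The convergence holds in total variation, at a power rate that is uniform in time and in the damping, and it comes with a pointwise lower bound with the sharp constant.

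\section{Introduction}

The subject of this article is the turbulent regime of the three waves kinetic equation
\begin{align}
&\sqrt x\,\Big(\frac{\partial f}{\partial t}+\nu(x)f\Big)=Q(f)+\kappa\,Q_1(f)+S,\qquad t>0,\ x>0,\label{eq}\\
&Q(f)(x)=\int_0^x\big[f(y)f(x-y)-f(x)\big(f(y)+f(x-y)\big)\big]dy\nonumber\\
&\hskip 2cm+2\int_0^\infty\big[f(x+y)\big(f(x)+f(y)\big)-f(x)f(y)\big]dy,\\
&Q_1(f)(x)=2\int_x^\infty f(y)\,dy-xf(x).
\end{align}
Here $f$ is the occupation number of the states of energy $x=|p|^2$, so that $\sqrt x f$ is the density of the number of waves. The term $S$ is a source and $\nu$ is a damping rate.

In a Bose gas slightly below its critical temperature, the collisions that involve the condensate lead to the equation (cf. \cite{Eck,KD})
\begin{align*}
&\frac{\partial n}{\partial t}=n_c\iint\big[R(p,p_1,p_2)-R(p_1,p,p_2)-R(p_2,p_1,p)\big]dp_1dp_2,\\
&R(p,p_1,p_2)=\delta(|p|^2-|p_1|^2-|p_2|^2)\,\delta(p-p_1-p_2)\big[n_1n_2-n(1+n_1+n_2)\big],
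\end{align*}
where $n_c$ is the density of the condensate. For $n=f(t,|p|^2)$ the right hand side equals $\frac{\pi n_c}{2\sqrt x}(Q(f)+Q_1(f))$. We treat the condensate as a reservoir of constant density and absorb the factor $\pi n_c/2$ in the time variable. Adding a source and a damping then gives \eqref{eq} with $\kappa=1$. The case $\kappa=0$ is the wave turbulence equation of the cubic Schr\"odinger equation on a strong condensate \cite{DNPZ}.

For $S=\nu=0$, global measure valued solutions were constructed in \cite{KV} ($\kappa=0$) and \cite{CE} ($\kappa=1$). Escobedo \cite{E1} solved the linearization around the equilibrium $1/x$, by the Mellin transform method that Balk and Zakharov \cite{BZ} had designed for turbulent spectra. That work was continued in \cite{E2} for the Planck distribution, and in \cite{E3} for local solutions of the nonlinear equation.

\subsection{The energy cascade.}
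Besides $1/x$, the operator $Q$ vanishes on a second power law, the Kolmogorov--Zakharov (KZ) spectrum
\begin{equation}\label{KZ}
\gamma_*\sqrt P\,k(x),\qquad k(x)=x^{-3/2},\qquad \gamma_*=\frac1{2\sqrt{\pi-4\ln2}} .
\end{equation}
It carries a constant flux of energy $P$ from $x=0$ to $x=\infty$. The number $\pi-4\ln 2$ is $-W(1)$, where $W$ is the Mellin symbol of \cite{E1}. The spectrum \eqref{KZ} and its constant were derived formally by Zhu, Krstulovic and Nazarenko \cite{ZKN}, who tested them numerically and used them to interpret the experiment \cite{Do}.

The central prediction of wave turbulence \cite{ZLF} is that such a spectrum is universal. It should appear between the forcing and dissipation scales whatever the initial state, and it should depend on the source only through the injected power.

The rigorous results in the literature that identify a KZ spectrum are, to our knowledge, perturbative. Linear stability is studied in \cite{BZ,EMV}. For the four waves equation, Collot, Dietert and Germain \cite{CDG} proposed that forced solutions with arbitrary data develop KZ tails. They constructed stationary solutions close to the mass cascade $x^{-7/6}$, and Wang \cite{Wa} proved the dynamical stability of that cascade under small perturbations. For large data, a transfer of energy to infinity is known for some three waves equations \cite{KV,ST}, without the KZ law. For coagulation equations with injection, the stationary states obey the expected power law up to multiplicative constants, in an averaged sense \cite{F1}. For some kernels there are constant flux solutions that are not power laws \cite{F2}. Universality therefore does not follow from scaling and locality alone.

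\subsection{Main results.}
For a measure $h$ on $(0,\infty)$ we write $\la h,\varphi\ra=\int\varphi\,dh$ and
\[
m_r(h)=\int_{[r,2r]}\sqrt x\,d|h|,\qquad \|h\|=\sup_{r>0}m_r(h).
\]
Functions are identified with measures. Let $\TT$ be the set of compactly supported $\varphi\in C^2([0,\infty))$ with $\varphi(0)=0$, and let
\begin{align*}
&\QQ(f,h;\varphi)=\iint\Delta_\varphi(x,y)\,df(x)\,dh(y),\\
&\Delta_\varphi(x,y)=\varphi(x+y)+\varphi(|x-y|)-2\varphi(\max(x,y)).
\end{align*}
Following \cite{KV,CE}, a \emph{weak solution} of \eqref{eq} is a vaguely continuous family $(f_t)_{t\ge0}$ of non negative measures on $(0,\infty)$, with $\|f_t\|$ bounded on bounded time intervals, such that for all $\varphi\in\TT$
\begin{equation}\label{weak}
\frac d{dt}\la f,\sqrt x\varphi\ra=\QQ(f,f;\varphi)+\kappa\Big\la f,\,2\int_0^x\varphi-x\varphi\Big\ra+\la S,\varphi\ra-\la f,\nu\sqrt x\varphi\ra .
\end{equation}
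We make two assumptions.
\begin{itemize}
\item[(H1)] $S$ is a finite non negative measure with compact support in $(0,\infty)$, and $S\ge s_0\,dx$ on some interval, for some $s_0>0$. The injected power is $P=\int x\,dS$.
\item[(H2)] $\nu\ge0$ is continuous and non decreasing, $\kappa\ge0$, and
\[
\kappa\sqrt x\le\eps_0\big(\nu(x)+\sqrt P/x\big)\qquad\forall x>0,
\]
where $\eps_0\in(0,1/2]$ is the absolute constant of Theorem \ref{T2}.
\end{itemize}
Any non zero, non negative, continuous source with compact support in $(0,\infty)$ satisfies (H1). When $\kappa=0$, (H2) allows every non decreasing damping, including $\nu=0$. When $\kappa=1$, it asks that the occupation numbers \eqref{KZ} be large up to the energies where the damping dominates the spontaneous decay. The upper end of the inertial range is
\[
L(t)=\min\big(\sqrt P\,t,\ x_d\big),\qquad x_d=\sup\{x>0;\ x\nu(x)\le\sqrt P\}\in(0,\infty].
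\]

\begin{theo}\label{T1}
Assume (H1) and (H2), and let $f$ be any weak solution of \eqref{eq}. There exist $\alpha>0$ and $C>0$, depending only on $S/P$ and on an upper bound for $\|f_0\|/\sqrt P$, such that for all $t>0$ and $R>0$,
\begin{align}
&\int_{[R,2R]}\sqrt x\;d\big|f_t-\gamma_*\sqrt P\,k\big|\le C\sqrt P\,\Big(\frac1R+\frac R{L(t)}\Big)^\alpha,\label{main1}\\
&f_t\ge\Big(\gamma_*-C\Big(\frac1R+\frac R{L(t)}\Big)^\alpha\Big)\sqrt P\,k\quad\text{on }[R,2R].\label{main2}
\end{align}
\end{theo}

Each octave of the KZ spectrum contains $\gamma_*\sqrt P\ln2$ waves. So \eqref{main1} says that the relative error tends to zero, as a power, in the whole range $1\ll R\ll L(t)$. The constants do not depend on $\nu$, $\kappa$ or $t$. Stationary solutions are covered by letting $t\to\infty$. The proof uses the following bound, which is uniform in time and in scale.

\begin{theo}\label{T2}
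There exist absolute constants $\eps_0\in(0,1/2]$ and $C$ such that, under (H1) and (H2), every weak solution satisfies
\begin{equation}\label{bound}
\sup_{t\ge0}\|f_t\|\le C\big(\|f_0\|+\sqrt P\big).
\end{equation}
A weak solution exists for every $f_0\ge0$ such that $\la f_0,\sqrt x\ra<\infty$.
\end{theo}

Since the errors in \eqref{main1} are summable over the octaves, they determine the number of waves up to a bounded term.

\begin{cor}\label{C3}
In the setting of Theorem \ref{T1}, whenever $L(t)\ge2$,
\[
\Big|\int_{(0,L(t)]}\sqrt x\,df_t-\gamma_*\sqrt P\,\ln L(t)\Big|\le C\sqrt P .
\]
If $\nu=\kappa=0$ and $\la f_0,x^{3/2}\ra<\infty$, then $\la f_t,\sqrt x\ra=\gamma_*\sqrt P\,\ln t+O(1)$ as $t\to\infty$.
\end{cor}
In the last case, the number of particles delivered to the condensate up to time $t$ is therefore $t\int dS-\gamma_*\sqrt P\ln t+O(1)$.

The lower bound on $S$ in (H1) cannot be dropped. For $\kappa=0$ and $S=\delta_1$ there is a weak solution supported on the integers (see the Appendix), and it violates \eqref{main1}. Our results are restricted to isotropic solutions and to a constant $n_c$, and the exponent $\alpha$ is not explicit. We claim neither uniqueness of weak solutions nor their convergence at the scale of the source.

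The proof rests on a one sided comparison principle. Because $k$ is convex, the linearization of $Q$ around $k$ has a positive kernel. The quadratic remainder has the right sign at a point where $f$ touches $\gamma k$ from above, however large $f-\gamma k$ may be elsewhere. There is no such principle from the other side: $Q(f)(1)>0$ for $f=k\1_{x\ge1}$. Upper bounds come instead from the energy flux, which is an increasing functional of $f$.

The positivity of the flux is the convexity property used in \cite{Lu,EV,KV,CE}. We also use Moser's estimate for powers of a supersolution \cite{Mo} in its non local form \cite{FK}, a commutator estimate of the type of \cite{DL}, and an iteration with tails as in \cite{Si}.

The bound \eqref{bound} is proved in Section 2. A first pointwise lower bound, with a non sharp constant, is obtained in Section 3. Theorem \ref{T1} and Corollary \ref{C3} are proved in Section 4. The computation of $\gamma_*$ and the existence of solutions are left to the Appendix.

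\section{The weak solutions. First properties.}

The letters $C$ and $c$ denote positive constants that may change from line to line. We put $[h]=\sum_{j\in\mathbb Z}2^{-|j|}m_{2^j}(h)$ and $\hat r=\max(r,1/r)$. Summation over dyadic intervals gives
\begin{equation}\label{tails}
|h|([r,\infty))\le C\|h\|r^{-1/2},\qquad\int_{(0,r]}y\,d|h|\le C\|h\|r^{1/2}.
\end{equation}

If $f$ is a weak solution, $t_0\ge0$ and $R,A>0$, then
\begin{equation}\label{scal}
\tilde f_t(x)=A^{-1}R^{3/2}f_{t_0+Rt/A}(Rx)
\end{equation}
is a weak solution for $t\ge-At_0/R$, with
\[
\tilde\nu(x)=\frac RA\nu(Rx),\quad\tilde\kappa=\frac{R^{3/2}}A\kappa,\quad\tilde S(x)=\frac{R^2}{A^2}S(Rx),\quad\tilde P=\frac P{A^2}.
\]
Moreover $m_r(\tilde f)=A^{-1}m_{rR}(f)$, and (H2) is preserved.

\subsection{The energy flux.}
Let $\varphi\in C^2([0,\infty))$ vanish at $0$ and be constant on $[Z,\infty)$. By Taylor's formula,
\begin{equation}\label{T}
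\Delta_\varphi(x,y)=\int_0^\infty\varphi''(z)T(x,y,z)\,dz,\qquad T=\big(x+y+z-2\max(x,y,z)\big)_+ .
\end{equation}
We have $|\Delta_\varphi|\le C_\varphi\min(x,y,1)^2$, and $\Delta_\varphi=0$ if $|x-y|\ge Z$. By \eqref{tails},
\[
\int|\Delta_\varphi(x,y)|\,d|f|(x)\le C_\varphi\|f\|\min(y^{3/2},y^{-1/2}),
\]
and therefore
\begin{equation}\label{Qb}
|\QQ(f,h;\varphi)|\le C_\varphi\|f\|\,[h].
\end{equation}
The same estimate shows that the complement of $[\eps,1/\eps]^2$ contributes at most $C_\varphi\eps\|f\|^2$ to $\QQ(f,f;\varphi)$. The right hand side of \eqref{weak} is thus continuous for the vague convergence, on sets where $\|f\|$ is bounded. In particular \eqref{weak} holds for every $t$. It is checked in the Appendix that
\begin{equation}\label{KZflux}
\QQ(k,k;\varphi)=-\gamma_*^{-2}\varphi'(0).
\end{equation}

Fix a probability density $\omega\in C_c((1,2))$ and let
\[
\theta(x)=\int\min(x,z)\,\omega(z)\,dz,\qquad\theta_r(x)=\theta(x/r).
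\]
The energy flux at the scale $r$ is the bilinear form
\[
\FF_r(f,h)=-r\,\QQ(f,h;\theta_r)=\iiint\omega(z)\,T(x,y,rz)\,dz\,df(x)\,dh(y).
\]
Its kernel is non negative, and $T(x,y,z)\ge\min(z-1,2-z)$ for $x,y,z\in[1,2]$. Together with \eqref{Qb} and scaling, this gives, for $f,h\ge0$,
\begin{equation}\label{Fb}
c\,m_r(f)\,m_r(h)\le\FF_r(f,h)\le C\|f\|\sum_j2^{-|j|}m_{2^jr}(h).
\end{equation}

For $Z\ge2r$, the function $\phi_{r,Z}=\theta_r-\theta_Z$ belongs to $\TT$ and is linear near $0$. It vanishes on $[2Z,\infty)$ and satisfies $0\le\phi_{r,Z}\le\min(x/r,2)$. We write $w_{r,Z}(h)=\la h,\sqrt x\phi_{r,Z}\ra$, so that $|w_{r,Z}(h)|\le C\|h\|\ln(Z/r)$. By \eqref{weak} and \eqref{Fb},
\begin{equation}\label{bal}
\frac d{dt}w_{r,Z}(f)+\frac cr\,m_r(f)^2+\la f,\nu\sqrt x\phi_{r,Z}\ra\le\frac CZ\|f\|^2+\la S,\phi_{r,Z}\ra+C\kappa\sqrt Z\,\|f\|,
\end{equation}
and $\la S,\phi_{r,Z}\ra\le P/r$.

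\subsection{The local form of the collision operator.}
For a measure $\sigma$ on $(0,\infty)$ with $\|\sigma\|<\infty$ let
\[
J_\sigma\varphi(x)=2\int\big[\varphi(x+y)+\varphi(x-y)-2\varphi(x)\big]d\sigma(y).
\]
This operator is symmetric and commutes with translations. By \eqref{tails} it is defined on bounded Lipschitz functions.

Given an interval $I=(x_1,x_2)$ with $0<x_1<x_2<\infty$, we put $y_I=x_1/4$ and denote by $h^I$ the restriction of $h$ to $(0,y_I]$. Let $\varphi\in C_c^2(I)$. If $\min(x,y)\le y_I$ and $\Delta_\varphi(x,y)\ne0$, then $\max(x,y)>y_I$. Hence
\begin{equation}\label{split}
\QQ(h,h;\varphi)=\la h,J_{h^I}\varphi\ra+\iint_{x,y>y_I}\Delta_\varphi\,dh\,dh .
\end{equation}

\begin{lem}\label{Llin}
Let $I=(1/2,4)$ and $\bar k=\min(k,k(1/8))$. For $\varphi\in C_c^2(I)$ and $\|h\|<\infty$,
\[
2\QQ(k,h;\varphi)=\Big\la h,\,J_{k-\bar k}\varphi-4\varphi\int_0^x\bar k\Big\ra+2\int\varphi(x)\la h,\KK(x,\cdot)\ra\,dx,
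\]
where, for $x\in I$ and $y>0$,
\begin{equation}\label{K}
c\min(y^2,y^{-3/2})\le\KK(x,y)\le C\min(y^2,y^{-3/2}).
\end{equation}
\end{lem}
\begin{proof}
The function $k-\bar k$ is supported in $(0,1/8]$, and it gives the term $J_{k-\bar k}$ as in \eqref{split}. The function $\bar k$ is integrable, and changes of variables give
\begin{align*}
&\int\Delta_\varphi(x,y)\bar k(x)\,dx=\int\varphi(x)\KK(x,y)\,dx-2\varphi(y)\int_0^y\bar k,\\
&\KK(x,y)=\bar k(|x-y|)+\bar k(x+y)-2\bar k(x)\1_{y<x}.
\end{align*}
Let $x\in I$. If $y\le x-1/8$, then $\KK$ is a second difference of the strictly convex function $k$, and it is comparable to $y^2$. If $x-1/8<y<x$, then $\KK\ge k(1/8)-2k(1/2)>0$. If $y\ge x$, then $\KK$ is comparable to $y^{-3/2}$.
\end{proof}

A function of the form $\chi(x)=\big((x-a)(b-x)\big)_+^3$, with $a<b$, satisfies
\begin{equation}\label{chi}
\chi(x+y)+\chi(x-y)-2\chi(x)\ge-C\min(y,1)^2\chi(x)\qquad\forall x\in\RR,\ y>0.
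\end{equation}
Indeed, $\chi$ is convex on $(-\infty,a+2\eta]$ and on $[b-2\eta,\infty)$ for some $\eta>0$. For $x\in[a+\eta,b-\eta]$ the value $\chi(x)$ is bounded from below. For the other $x$, the left hand side is non negative if $y\le\eta$, and it is always at least $-2\chi(x)$.

We denote by $\chi_1$ this function for $a=3/4$ and $b=3$, and put $\chi_r=\chi_1(\cdot/r)$. By \eqref{chi}, Lemma \ref{Llin} and scaling, for $h\ge0$,
\begin{equation}\label{pers0}
\QQ(h,h;\chi_r)\ge-\frac{C\|h\|}r\la h,\sqrt x\chi_r\ra,\qquad\QQ(k,h;\chi_r)\ge-\frac Cr\la h,\sqrt x\chi_r\ra .
\end{equation}
So the waves of an octave cannot disappear quickly. If $\|f\|\le M$ on $[s,t]$ and $r\nu(4r)+\kappa r^{3/2}\le M$, then \eqref{weak} and \eqref{pers0} give
\begin{equation}\label{pers}
m_r(f_s)\le Ce^{CM(t-s)/r}\int_{[r/2,4r]}\sqrt x\,df_t .
\end{equation}

\subsection{The uniform bound.}
The next lemma is used twice, here and in Section 4. It excludes a burst of waves coming down from the high energies.

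\begin{lem}\label{Lburst}
Let $h^n_t$, $-T_n\le t\le0$, be non negative measures such that $m_r(h^n_t)\le2\hat r^{\alpha_n}$ for all $r>0$, where $T_n\to\infty$ and $0\le\alpha_n\to0$. Suppose that there is $B\ge1$ such that, for all fixed $\tau>0$, $r>0$ and $Z\ge2r$, uniformly for $-\tau\le s\le t\le0$,
\begin{equation}\label{H}
w_{r,Z}(h^n_t)+\int_s^t\Big(\frac{m_r(h^n)^2}{Br}+D^n_{r,Z}\Big)dt'\le w_{r,Z}(h^n_s)+B\,\frac{t-s}Z+o(1).
\end{equation}
Suppose also that one of the following conditions holds.

(i) $D^n_{r,Z}=B^{-1}\la h^n,\sqrt x\phi_{r,Z}\1_{x>B}\ra$.

(ii) $D^n_{r,Z}=0$ and, for all fixed $r$ and $\tau$,
\[
\sup_{-\tau\le s\le0}m_r(h^n_s)\le Be^{B\tau/r}\int_{[r/2,4r]}\sqrt x\,dh^n_0+o(1).
\]
Then $m_1(h^n_0)\to0$.
\end{lem}
\begin{proof}
It is enough to argue along a subsequence, so we may assume that $h^n_0$ converges vaguely to some $h$. A bar denotes the mean over $t\in[-\tau,0]$, and $\limsup$ refers to $n\to\infty$.

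The bound on $m_r$ gives $\limsup\sup_tw_{r,Z}(h^n_t)\le C\ln(Z/r)$. By \eqref{H} with $Z=\tau$, it follows that $\limsup\overline{m_r^2}\le C(r/\tau)\ln(\tau/r)$ for $r\le\tau/2$. Hence $\limsup\overline{m_r}\le C(r/\tau)^{1/3}$ for every $r$. We sum over dyadic $r$, using dominated convergence and $\phi_{1,Z}\le2\min(x,1)$, and obtain
\[
\limsup\overline{\la h^n,\sqrt x\phi_{1,Z}\1_{x\le\rho}\ra}\le C(\rho/\tau)^{1/3}\qquad\forall\rho>0.
\]
Now take $r=1$ and $t=0$ in \eqref{H}, and average in $s$. For $Z\ge4$ we have $\phi_{1,Z}\ge1/2$ on $[1,Z/2]$, so
\begin{equation}\label{key}
\limsup\int_{[1,Z/2]}\sqrt x\,dh^n_0\le C\Big(\frac\rho\tau\Big)^{1/3}+C\frac\tau Z+2\limsup\overline{\la h^n,\sqrt x\phi_{1,Z}\1_{x>\rho}\ra}.
\end{equation}

In case (i), choose $\rho=B$ and $Z=\tau^2$. By \eqref{H}, the last term of \eqref{key} is at most $C\tau^{-1}\ln\tau$. The result follows by letting $\tau\to\infty$.

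In case (ii), first choose $Z=\tau$ and $\rho=2\tau$. The last term of \eqref{key} vanishes, and letting $\tau\to\infty$ gives $\int_{(1,\infty)}\sqrt x\,dh<\infty$. Next choose $\rho=\eps\tau$ and $Z=\tau/\eps$ with $\eps\in(0,1)$. By (ii), the last term is at most $C_\eps\int_{[\eps\tau/2,\infty)}\sqrt x\,dh$, which tends to zero as $\tau\to\infty$. Thus $\limsup m_1(h^n_0)\le C\eps^{1/3}$ for every $\eps$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of \eqref{bound}]
Suppose that no pair $(\eps_0,C)$ works. For each $n$ there is then a solution that satisfies (H2) with $\eps_0=1/n$, and a time interval $[0,T]$ on which
\[
A_n=\sup_t\|f_t\|>n\big(\|f_0\|+\sqrt P\big).
\]
Choose $t_0\le T$ and $R$ with $m_R(f_{t_0})\ge A_n/2$, and apply \eqref{scal} with $A=A_n$. We obtain solutions $f^n$ on intervals $[-\tau_n,0]$, with coefficients $\nu_n$ and $\kappa_n$, such that
\[
\|f^n_t\|\le1,\quad m_1(f^n_0)\ge\tfrac12,\quad\|f^n_{-\tau_n}\|\to0,\quad P_n\to0,\quad\kappa_n\le\frac Cn\big(\nu_n(1/2)+1\big).
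\]
The function $y=\la f^n,\sqrt x\chi_1\ra$ satisfies $y'\le C+C\kappa_n-\nu_n(1/2)\,y$. If $\nu_n(1/2)\to\infty$ along a subsequence, this gives $y(0)\to0$, which is false. So $\nu_n(1/2)$ is bounded and $\kappa_n\to0$.

Let $h^n_t=f^n_t$ for $t\ge-\tau_n$ and $h^n_t=0$ for $t<-\tau_n$. Since $w_{r,Z}(f^n_{-\tau_n})\to0$, inequality \eqref{bal} gives \eqref{H}, with the damping term in the place of $D^n_{r,Z}$. Suppose that $\nu_n(x)$ stays away from zero along a subsequence, for some $x$. Then, by the monotonicity of $\nu_n$, we are in case (i) of Lemma \ref{Lburst}. Otherwise $\nu_n\to0$ pointwise, and \eqref{pers} gives (ii). In both cases the lemma contradicts $m_1(f^n_0)\ge1/2$.
\end{proof}

\section{Further properties of the solutions.}

From now on (H1) and (H2) hold. By \eqref{scal} with $R=1$ we may assume that $P=1$, and by \eqref{bound} that $\|f_t\|\le M$ for all $t$. Unless stated otherwise, constants depend only on $M$, on $S$ and on the fixed intervals under consideration. Let
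\[
\delta(t,R)=\min\Big(1,\ \frac1R+\frac R{L(t)}\Big).
\]

We say that we work \emph{in the frame} $(t_0,R)$ when $f$ is replaced by \eqref{scal} with $A=1$ and the tildes are dropped. If $x_d<\infty$, then $\nu\le1/x_d$ on $(0,x_d]$, and $\kappa x_d^{3/2}\le1$ by (H2). If $x_d=\infty$, then $\nu=\kappa=0$. So if $\delta=\delta(t_0,R)<1$, we have in the frame $(t_0,R)$
\begin{equation}\label{frame}
\kappa\le\delta,\qquad\nu\le\delta\ \text{ on }(0,1/\delta],\qquad\operatorname{supp}S\subset(0,C\delta],\qquad\int x\,dS=1 .
\end{equation}
Moreover $R\ge1/\delta$ and, for $-1/(2\delta)\le t\le0$ and $r>0$,
\begin{equation}\label{doub}
\delta(t_0+Rt,\,rR)\le\frac1{rR}+2r\delta\le3\hat r\,\delta .
\end{equation}

Let $\gamma\in[0,\gamma_*]$ and $d=f-\gamma k$, and let $\varphi\in\TT$ be linear near $0$. By \eqref{KZflux} and \eqref{frame}, for $\delta$ small enough in terms of $\varphi$,
\begin{equation}\label{deq}
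\frac d{dt}\la d,\sqrt x\varphi\ra=\Big(1-\frac{\gamma^2}{\gamma_*^2}\Big)\varphi'(0)+\QQ(f+\gamma k,d;\varphi)+O_\varphi(\delta).
\end{equation}
Take $\varphi'(0)=1$, multiply by a fixed function of $C_c^1((-1,0))$ with integral one, and integrate by parts in time. By \eqref{Qb},
\begin{equation}\label{pin}
\gamma_*-\gamma\le C\int_{-1}^0[f_t-\gamma k]\,dt+C\delta .
\end{equation}

\subsection{A minimum principle.}
Let $I=(x_1,x_2)$, and suppose that $\kappa$, $\nu(x_2)$ and $S(I)$ are bounded by a constant. By \eqref{split}, the equation may be written in $I$ as
\begin{equation}\label{loc}
\sqrt x\,\partial_tf=J_{f^I}f+G-\lambda f,\qquad0\le\lambda\le C,\quad G(I)\le C,\quad G\ge S+\Gamma,
\end{equation}
where $\Gamma$ is the measure defined by $\la\Gamma,\varphi\ra=\iint_{x,y>y_I}\varphi(|x-y|)\,df\,df$.

Let $\rho_\eps$ be an even smooth mollifier supported in $(-\eps,\eps)$, with $\eps<y_I$, and let
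\[
h^\eps=x^{-1/2}\rho_\eps*(\sqrt x\,h).
\]
Testing with $\rho_\eps(x-\cdot)$ turns $\sqrt x\,\partial_th$ into $\sqrt x\,\partial_th^\eps$, and $J_\sigma h$ into $J_\sigma(\rho_\eps*h)$. Suppose that $\|h\|$ and $\|\sigma\|$ are bounded and that $\sigma\ge0$ is supported in $(0,y_I]$. The function
\[
q=\rho_\eps*h-h^\eps=\int\rho_\eps(x-y)\big(1-\sqrt{y/x}\,\big)dh(y)
\]
satisfies $\|q\|_{L^1}\le C\eps$ and $\|q'\|_{L^1}\le C$ on $(x_1-y_I,x_2+y_I)$. By \eqref{tails},
\begin{equation}\label{comm}
\|J_\sigma(\rho_\eps*h)-J_\sigma h^\eps\|_{L^1(I)}\le C\int\min(\eps,y)\,d\sigma(y)\le C\sqrt\eps .
\end{equation}

\begin{lem}\label{Lmin}
For $t\in[-1,0]$ let $h_t=f_t-\gamma k$, with $\gamma\ge0$, be non negative on $(x_1/2,2x_2)$. Let $\sigma_t\ge0$ be supported in $(0,y_I]$, and let $\|h_t\|+\|\sigma_t\|\le M'$. Suppose that for all $0\le\varphi\in C_c^2(I)$,
\[
\frac d{dt}\la h,\sqrt x\varphi\ra\ge\la h,J_{\sigma_t}\varphi-M'\varphi\ra+\big(\Sigma_1(t)-\Sigma_2\big)\int\varphi\,dx,
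\]
where $\Sigma_1\ge0$ is bounded and $\Sigma_2\ge0$ is constant. Then, on every compact $I'\subset I$,
\[
h_0\ge\Big(c\int_{-1}^0\Sigma_1\,dt-C\,\Sigma_2\Big)dx,
\]
with $c$ and $C$ depending only on $I$, $I'$ and $M'$.
\end{lem}
\begin{proof}
Let $\chi$ be a function as in \eqref{chi}, compactly supported in $I$ and positive on $I'$. Then $J_{\sigma_t}\chi\ge-C\chi$. By \eqref{comm}, on the support of $\chi$ and for small $\eps$,
\[
\sqrt x\,\partial_th^\eps\ge J_{\sigma_t}h^\eps-C'h^\eps+\Sigma_1-\Sigma_2-e,\qquad\|e(t)\|_{L^1}\le C\sqrt\eps .
\]
Let $b=\beta(t)\chi(x)-C''\Sigma_2(t+1)$, where $\beta'=c''\Sigma_1-C''\beta$ and $\beta(-1)=0$. For $c''$ small and $C''$ large, $b$ satisfies the opposite inequality on the support of $\chi$, without the term $e$.

Let $U=(b-h^\eps)_+$ on $(x_1-y_I,x_2+y_I)$, extended by zero. This Lipschitz function vanishes outside the support of $\chi$, and $U(-1)=0$. On the set $\{U>0\}$ we have $\sqrt x\,\partial_tU\le J_{\sigma_t}U+|e|$. Outside this set $J_{\sigma_t}U\ge0$, while $\int_\RR J_{\sigma_t}U=0$. Therefore $\int\sqrt x\,U(0)\,dx\le C\sqrt\eps$, and we let $\eps\to0$.
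\end{proof}

Apply the lemma in the original variables, with $h=f$ and $\Sigma_1=s_0$, on the interval of (H1). It gives $0<a<b$ such that $f_t\ge c\,dx$ on $[a,b]$ as soon as $L(t)$ is large. In a frame $(t_0,R)$ with $\delta$ small, this reads
\begin{equation}\label{pump}
f_t\ge cR^{3/2}dx\quad\text{on }[a/R,b/R],\qquad-2\le t\le0 .
\end{equation}
A lower bound of this type has a regularizing effect at the larger scales.

\begin{lem}\label{Lsm}
Suppose that \eqref{loc} holds for $t\in[-1,0]$, and that $f_t\ge c\,r^{-3/2}dx$ on $[a'r,b'r]$ for these $t$, where $0<a'<b'$ are fixed and $r$ is small. Then, for every compact $I'\subset I$ and $0<\ell\le r$,
\[
|f_0-f_0^\ell|(I')\le C\big(\ell/r+\sqrt r\big).
\]
\end{lem}
\begin{proof}
Write $f^I=\sigma+\sigma'$, where $\sigma'=c\,r^{-3/2}\1_{[a'r,b'r]}dy$ and $\sigma\ge0$. Then $J_{\sigma'}U=\mu(p*U-U)$, where $\mu$ is comparable to $r^{-1/2}$ and $p$ is a probability density whose variation is at most $C/r$.

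Let $\eps<\ell$ and $U=f^\eps-f^\ell$, and fix $0\le\zeta\in C_c^2(I)$ equal to $1$ on $I'$. By \eqref{loc} and \eqref{comm}, on the support of $\zeta$,
\[
\sqrt x\,\partial_tU=J_\sigma U-\mu U+\mu\,p*U+e,\qquad\|e\|_{L^1}\le C .
\]
Up to an error $C\ell$ in $L^1$ we have $U=(\rho_\eps-\rho_\ell)*f$, so that $\int\zeta|p*U|\le C\ell/r$. Multiply the equation by $\zeta\operatorname{sign}U$ and integrate. Since $\operatorname{sign}(U)J_\sigma U\le J_\sigma|U|$ and $|J_\sigma\zeta|\le C$,
\[
\frac d{dt}\int\zeta\sqrt x\,|U|\le-\mu\int\zeta|U|+C\mu\frac\ell r+C .
\]
Thus $\int\zeta|U(0)|\le C(e^{-c\mu}+\ell/r+1/\mu)$, and we let $\eps\to0$.
\end{proof}

\subsection{A first lower bound in the inertial range.}

\begin{prop}\label{Plow}
There exist $\gamma_0\in(0,\gamma_*)$ and $\delta_0>0$ such that $f_t\ge\gamma_0k$ on $[R,2R]$ whenever $\delta(t,R)\le\delta_0$.
\end{prop}
\begin{proof}
\emph{Step 1: there are waves near every scale.} Take $\gamma=0$ in \eqref{pin}. Since $\|f\|\le M$, for $\delta$ small there is $s\in[-1,0]$ such that $f_s$ has mass at least $c$ on a fixed compact interval. We transport this bound to $t=0$ by \eqref{pers}. In the original variables, there are then $K\ge2$ and $\delta_1>0$ such that
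\begin{equation}\label{mass}
\int_{[R/K,KR]}\sqrt x\,df_t\ge c\qquad\text{if }\delta(t,R)\le\delta_1 .
\end{equation}

From now on we work in a frame $(t_0,R)$ with $\delta$ small, and we take $I=(1/(2K),2K)$ and $t\in[-1,0]$. Let $\psi_t(\xi)=\int(1-\cos\xi y)\,df^I_t(y)$.

Suppose first that $8K\le|\xi|\le\delta_1R/(2K)$. By \eqref{doub}, we may apply \eqref{mass} at the scale $r=1/(K|\xi|)$. This gives $f_t([K^{-2}/|\xi|,1/|\xi|])\ge c|\xi|^{1/2}$, and so $\psi_t(\xi)\ge c|\xi|^{1/2}$. For $|\xi|\ge\delta_1R/(2K)$, \eqref{pump} gives $\psi_t(\xi)\ge cR^{1/2}$. Therefore
\begin{equation}\label{symb}
1+\psi_t(\xi)\ge c\min(1+|\xi|,R)^{1/2}\qquad\forall\xi\in\RR .
\end{equation}

\emph{Step 2: Moser's estimate.} Let $\ell=R^{-5/4}$ and $v=f^\ell$. Let $p=9/10$ and $U=(1+v)^{p/2}$. Fix $\zeta\in C_c^2(I)$ with $0\le\zeta\le1$, equal to $1$ on an open interval $I'\supset[1/K,K]$, and let $V=\zeta U$.

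By \eqref{loc} and \eqref{comm}, $\sqrt x\,\partial_tv\ge J_{f^I}v-Cv-e$ on the support of $\zeta$, with $\|e\|_{L^1}\le C$. We multiply by the bounded function $p\,\zeta^2(1+v)^{p-1}$ and use the elementary inequality
\[
p\,s^{p-1}(s'-s)\ge s'^{\,p}-s^p+c\,\big(s'^{\,p/2}-s^{p/2}\big)^2,\qquad s,s'>0 .
\]
Since $U$ is locally bounded in $L^2$ and $|J_{f^I}(\zeta^2)|\le C$, we obtain
\[
\frac d{dt}\int\sqrt x\,V^2dx\ge c\iint\zeta(x)^2|U(x+y)-U(x)|^2dx\,df^I(y)-C .
\]
In the double integral we may replace $\zeta(x)(U(x+y)-U(x))$ by $V(x+y)-V(x)$, at a cost $C\int y^2df^I\le C$. We integrate in time and use Plancherel's identity and \eqref{symb}. There is then a set $E\subset[-1,0]$, of measure at least $1/2$, such that
\begin{equation}\label{Hs}
\int\min(1+|\xi|,R)^{1/2}\,|\widehat V(t,\xi)|^2d\xi\le C\qquad\forall t\in E .
\end{equation}

\emph{Step 3: a lower bound for the gain term.} Fix $t\in E$. Split $V=V_1+V_2$ into the frequencies $|\xi|\le R$ and $|\xi|>R$. By \eqref{Hs} and Sobolev's inequality, $\|V_1\|_{L^{5/2}}\le C$ and $\|V_2\|_{L^2}^2\le CR^{-1/2}$. Also $v\le C/\ell$, so that $\|V\|_\infty\le CR^{9/16}$. Since
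\[
V^{5/2}\le C|V_1|^{5/2}+4\|V\|_\infty^{1/2}|V_2|^2,
\]
we get $\int V^{5/2}\le C$, and hence $\int_{I'}v^{9/8}\le C$. On the other hand $\int_{I'}v\ge c$ by \eqref{mass}. It follows from H\"older's inequality that $v\ge c$ on a subset of $I'$ of measure at least $c$.

Let $F=\min((V-1)_+,1)$. Then $0\le F\le\min(v,1)$, $F$ is supported in the support of $\zeta$, and $\int F^2\ge c$. By \eqref{Hs},
\[
\|F(\cdot+z)-F\|_{L^2}^2\le\|V(\cdot+z)-V\|_{L^2}^2\le C\big(|z|^{1/2}+R^{-1/2}\big).
\]
So there is a fixed $z_0\le1/(2K)$ such that $\int F(x)F(x+z)\,dx\ge c$ for $|z|\le z_0$ and $R$ large.

By \eqref{pump} and Lemma \ref{Lsm} with $r=1/R$, the total variation of $f_t-v$ on the support of $\zeta$ is at most $CR^{-1/4}$. Let $F_1$ be the minimum of $F$ and of the density of the absolutely continuous part of $f_t$. Then $F_1\le f_t$, $F_1\le1$ and $\|F-F_1\|_{L^1}\le CR^{-1/4}$. Therefore, for $R$ large,
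\[
\int F_1(x)F_1(x+z)\,dx\ge c\qquad\text{for }|z|\le z_0 .
\]

\emph{Step 4: conclusion.} Write \eqref{loc} on the interval $(z_0/8,z_0)$. By Step 3, $\Gamma\ge c\,dx$ on this interval for $t\in E$. Lemma \ref{Lmin} with $\Sigma_1=c\1_E$ gives $f_0\ge c\,dx$ on $[z_0/4,z_0/2]$. This is the claim at the scale $z_0R/4$, and $z_0$ is a fixed number.
\end{proof}

\begin{cor}\label{Cmod}
Let $C_0=2/\delta_0$. In a frame $(t_0,R)$ with $\delta$ small, for all $t\in[-1,0]$,
\begin{align*}
&f_t\ge\gamma_0k\quad\text{on }[C_0/R,1],\\
&f_t\big([x-C_0/R,\,x+C_0/R]\big)\le C\delta^{1/4}\qquad\forall x\in(1/2,4).
\end{align*}
\end{cor}
\begin{proof}
The first bound holds for all $t\in[-2,0]$, by Proposition \ref{Plow} and \eqref{doub}. We may then apply Lemma \ref{Lsm} on $I=(1/4,8)$, with $r=R^{-1/2}$ and $\ell=R^{-3/4}$. Up to an error $CR^{-1/4}$ in total variation, $f_t$ has a density bounded by $CR^{3/4}$. The second bound follows, since $1/R\le\delta$.
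\end{proof}

\section{Convergence to the Kolmogorov--Zakharov spectrum.}

We measure the distance to the KZ spectrum in two ways:
\begin{align*}
&\overline e(t,R)=m_R(f_t-\gamma_*k),\\
&\underline e(t,R)=\min\big\{e\ge0;\ f_t\ge(\gamma_*-e)k\ \text{ on }[R,2R]\big\}.
\end{align*}
Both are bounded by $M+\gamma_*$. For $\alpha\in(0,1/8]$ and $T<\infty$, let
\[
\overline E=\sup_{0\le t\le T,\ R>0}\frac{\overline e(t,R)}{\delta(t,R)^\alpha},\qquad\underline E=\sup_{0\le t\le T,\ R>0}\frac{\underline e(t,R)}{\delta(t,R)^\alpha}.
\]
These numbers are finite, because $\delta(t,R)\ge\min(1,2/\sqrt T)$. We must bound them independently of $T$, for some $\alpha$.

\subsection{The lower bound controls the total variation.}

\begin{prop}\label{Pup}
There exist $\alpha_1\in(0,1/8]$ and $C_1$ such that $\overline E\le C_1(\underline E+1)$ for all $\alpha\le\alpha_1$ and all $T$.
\end{prop}
\begin{proof}
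Suppose not. Then there are exponents $\alpha_n\to0$, times $T$ and solutions, with the same $M$ and $S$, such that $\overline E>n(\underline E+1)$. Choose $(t_n,R_n)$ with $\overline e(t_n,R_n)\ge e_n/2$, where $\delta_n=\delta(t_n,R_n)$ and $e_n=\overline E\delta_n^{\alpha_n}$. The numbers $e_n$ are bounded and $\delta_n\le\delta_n^{\alpha_n}\le e_n/n$. In particular $\delta_n\to0$.

In the frame $(t_n,R_n)$ let $d=f-\gamma_*k$ and $h^n=d_+/e_n$. By \eqref{doub}, for $-1/(2\delta_n)\le t\le0$ and all $r>0$,
\[
m_r(h^n_t)\le2\hat r^{\alpha_n},\qquad m_r(d_-)\le\frac{2e_n}n\,\hat r^{\alpha_n}.
\]
In particular $m_1(h^n_0)\ge1/2-o(1)$. For a fixed test function $\varphi\in\TT$ that is linear near $0$, these bounds, \eqref{deq} and \eqref{Qb} give
\begin{align*}
&\la d,\sqrt x\varphi\ra=e_n\big(\la h^n,\sqrt x\varphi\ra+o(1)\big),\\
&\frac d{dt}\la d,\sqrt x\varphi\ra=e_n\big(\QQ(f+\gamma_*k,h^n;\varphi)+o(1)\big).
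\end{align*}

Take first $\varphi=\phi_{r,Z}$. By \eqref{Fb}, for $n$ large,
\[
\FF_r(f+\gamma_*k,h^n)\ge c\,m_r(h^n)\ge\tfrac c3\,m_r(h^n)^2,\qquad\FF_Z(f+\gamma_*k,h^n)\le C .
\]
So \eqref{H} holds with $D^n_{r,Z}=0$.

Take next $\varphi=\chi_r$. Since $f+\gamma_*k=2\gamma_*k+e_nh^n-d_-$, the inequalities \eqref{pers0} give
\[
\QQ(f+\gamma_*k,h^n;\chi_r)\ge-\frac Cr\la h^n,\sqrt x\chi_r\ra-o(1).
\]
By Gronwall's lemma, condition (ii) of Lemma \ref{Lburst} holds. That lemma gives $m_1(h^n_0)\to0$, a contradiction.
\end{proof}

\subsection{Improvement of the lower bound.}

\begin{prop}\label{Pdown}
There exist $\alpha\in(0,\alpha_1]$ and $C$ such that $\underline E\le C$ for all $T$.
\end{prop}
\begin{proof}
The proof uses four constants, which will be fixed in this order: $K\ge8$ large, $\eta\in(0,1/2)$ small, $\alpha\le\alpha_1$ such that $(3K)^\alpha\le1+\eta$, and $\delta_2$ small. All the other constants are independent of them.

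We may assume that $\underline E\ge1$. Choose $(t_0,R)$ such that
\begin{equation}\label{ext}
\underline e(t_0,R)\ge(1-\eta)e,\qquad\text{where }\delta=\delta(t_0,R),\quad e=\underline E\,\delta^\alpha\ge\delta^{1/8}.
\end{equation}
If $\delta\ge\delta_2$, then $\underline E\le2\gamma_*\delta_2^{-\alpha}$ and we are done. We show that $\delta<\delta_2$ is impossible.

Work in the frame $(t_0,R)$, with $t\in[-1,0]$, and let
\[
\gamma=\max\big(\gamma_*-(1+\eta)e,\ \gamma_0\big),\qquad d=f-\gamma k .
\]
By \eqref{doub}, the definition of $\underline E$ and Proposition \ref{Plow}, we have $d\ge0$ on $[1/K,K]$. Together with \eqref{ext}, this gives $e/2\le\gamma_*-\gamma\le2e$. By Proposition \ref{Pup},
\begin{equation}\label{dtail}
m_r(d)\le Ce\,\hat r^{1/4}\qquad\forall r>0 .
\end{equation}

\emph{Step 1: the missing flux is carried by $d$.} By \eqref{pin}, $\int_{-1}^0[d_t]\,dt\ge ce$ if $\delta_2$ is small. By \eqref{dtail}, the scales $2^j$ with $|j|$ large contribute little to $[d_t]$. There is thus a constant $K_1$ such that, for $K\ge K_1$,
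\begin{equation}\label{dmass}
\int_{-1}^0d_t\big([1/K_1,K_1]\big)\,dt\ge ce .
\end{equation}

\emph{Step 2: $d$ is a supersolution.} Let $I=(1/2,4)$, so that $y_I=1/8$, and let $0\le\varphi\in C_c^2(I)$. By \eqref{frame}, the damping and the negative part of the term in $\kappa$ are at least $-C\la d,\varphi\ra-C\delta\int\varphi$. Since $\QQ(k,k;\varphi)=0$, we have $\QQ(f,f;\varphi)=2\gamma\QQ(k,d;\varphi)+\QQ(d,d;\varphi)$. We use Lemma \ref{Llin} for the first term and \eqref{split} for the second:
\begin{align}
\frac d{dt}\la d,\sqrt x\varphi\ra\ge{}&\la d,J_\sigma\varphi\ra+2\gamma\int\varphi(x)\la d,\KK(x,\cdot)\ra dx+\iint_{x,y>1/8}\Delta_\varphi\,dd\,dd\nonumber\\
&-C\la d,\varphi\ra-C\delta\int\varphi .\label{dsup}
\end{align}
Here $\sigma$ is the restriction of $f-\gamma\bar k$ to $(0,1/8]$. We estimate the first three terms on the right hand side in turn.

On $[1/K,1/8]$ we have $f\ge\gamma k\ge\gamma\bar k$. On $[C_0/R,1/K]$, Corollary \ref{Cmod} gives $f\ge\gamma_0K^{3/2}\ge\gamma\bar k$, if $K$ is large. Hence $\sigma_-\le C\1_{(0,C_0/R]}\,dy$. Since $0\le d\le f$ near $I$, the second part of Corollary \ref{Cmod} gives
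\[
\la d,J_{\sigma_-}\varphi\ra\le C\int\varphi(x)\,f\big([x-C_0/R,\,x+C_0/R]\big)\,dx\le C\delta^{1/4}\int\varphi .
\]

For the second term we use \eqref{K}, \eqref{dtail}, the bound $\gamma\ge\gamma_0$, and the fact that $d\ge0$ on $[1/K,K]$. For $x\in I$,
\[
2\gamma\la d,\KK(x,\cdot)\ra\ge c\,d\big([1/K_1,K_1]\big)-CeK^{-3/4}.
\]

In the double integral, the terms $\varphi(x+y)$ and $-2\varphi(\max(x,y))$ involve only $x,y\in(1/8,4)$, where $d\ge0$. Their sum is at least $-C\la d,\varphi\ra$. On $(1/8,\infty)$ we have $d_-\le\gamma_*k\1_{x>K}$. By \eqref{dtail}, the term $\varphi(|x-y|)$ is then at least
\[
-2\iint_{x,y>1/8}\varphi(|x-y|)\,dd_-(x)\,dd_+(y)\ge-C\int\varphi\int_{y>K/2}y^{-3/2}dd_+(y)\ge-CeK^{-3/4}\int\varphi .
\]

Thus \eqref{dsup} implies the hypothesis of Lemma \ref{Lmin} for $h=d$, with the measure $\sigma_+\le f$ and with
\[
\Sigma_1(t)=c\,d_t\big([1/K_1,K_1]\big),\qquad\Sigma_2=CeK^{-3/4}+C\delta^{1/4}\le Ce\big(K^{-3/4}+\delta_2^{1/8}\big).
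\]

\emph{Step 3: conclusion.} By Lemma \ref{Lmin} and \eqref{dmass}, there is $c_1\in(0,1)$ such that, on $[1,2]$,
\[
d_0\ge\big(2c_1-CK^{-3/4}-C\delta_2^{1/8}\big)\,e\,dx .
\]
Fix $K$ so large that $CK^{-3/4}\le c_1/2$ and the previous requirements hold. Then fix $\eta=c_1/3$, then $\alpha$, and finally $\delta_2$. We obtain $f_0\ge(\gamma+c_1e)k$ on $[1,2]$. Hence $\underline e(t_0,R)\le(1+\eta-c_1)e<(1-\eta)e$, which contradicts \eqref{ext}.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{T1}]
By Propositions \ref{Pup} and \ref{Pdown}, $\overline e(t,R)+\underline e(t,R)\le C\delta(t,R)^\alpha$ for all $t$ and $R$. These are \eqref{main1} and \eqref{main2} for $P=1$. The general case follows from \eqref{scal} with $R=1$ and $A=\sqrt P$. By \eqref{bound}, the constant $M$ depends only on an upper bound for $\|f_0\|/\sqrt P$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Corollary \ref{C3}]
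Let $P=1$. Summing \eqref{main1} over dyadic $R\in[1,L(t)]$ shows that the number of waves in $[1,L(t)]$ is $\gamma_*\ln L(t)+O(1)$.

For the waves in $(0,1]$, use \eqref{bal} with $Z=1$ and $r\le1/2$. Its right hand side is bounded uniformly in $r$, because $\kappa\le1$ and $\la S,\phi_{r,1}\ra\le2\int dS$. Hence $\int_{t-1}^tm_r(f_s)^2ds\le Cr\ln(1/r)$. By summation over dyadic $r$, there is $s\in[t-1,t]$ such that $\int_{(0,2]}\sqrt x\,df_s\le C$. By \eqref{bal} again,
\[
w_{r,1}(f_t)\le w_{r,1}(f_s)+C\le C .
\]
As $r\to0$, $\phi_{r,1}$ increases to $\theta(\infty)-\theta$, which is at least $\theta(\infty)-1>0$ on $(0,1]$. So $\int_{(0,1]}\sqrt x\,df_t\le C$, and the first claim follows.

If $\nu=\kappa=0$, then $L(t)=t$. Letting $Z\to\infty$ in \eqref{bal} gives
\[
\la f_t,\sqrt x\theta_r\ra\le\frac{\la f_0,x^{3/2}\ra+t}r .
\]
The choice $r=t$ bounds the number of waves in $[t,\infty)$.
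\end{proof}

\section{Appendix}

\subsection{The constant $\gamma_*$.}
The kernel $T$ in \eqref{T} is symmetric in its three variables and homogeneous of degree one. Hence
\[
\Pi=\iint T(x,y,z)\,k(x)k(y)\,dx\,dy
\]
does not depend on $z$, and $\QQ(k,k;\varphi)=\Pi\int\varphi''=-\Pi\,\varphi'(0)$. The function $\Psi(y)=-4\sqrt y$ satisfies $\Psi''=k$, so that $\int T(x,y,1)k(y)\,dy=\Delta_\Psi(x,1)$. With the change $x\to1/x$ on $(1,\infty)$,
\[
\Pi=4\int_0^1\big(x^{-3/2}+x^{-1}\big)\,g(x)\,dx,\qquad g(x)=2-\sqrt{1+x}-\sqrt{1-x}.
\]
An integration by parts in the first integral, and the substitutions $s=\sqrt{1\pm x}$ in the second, give
\begin{align*}
&\int_0^1x^{-3/2}g\,dx=\pi-4+2\sqrt2-2\ln(1+\sqrt2),\\
&\int_0^1x^{-1}g\,dx=4-2\sqrt2-4\ln2+2\ln(1+\sqrt2).
\end{align*}
So $\Pi=4(\pi-4\ln2)=\gamma_*^{-2}$, which proves \eqref{KZflux}.

\subsection{Existence of weak solutions.}
Let $X=\{\ell,2\ell,\dots,N\ell\}$. Move the measures $\sqrt x f_0$ and $S$ to the lattice by the map $x\mapsto\ell\lceil x/\ell\rceil$, and restrict them to $X$. We look for $f_t$ supported in $X$ and satisfying \eqref{weak} for all functions $\varphi$ that vanish outside $X$, with $2\int_0^x\varphi-x\varphi(x)$ replaced by
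\[
2\ell\sum_{y\in X,\ y<x}\varphi(y)-(x-\ell)\varphi(x).
\]
This is a finite system of differential equations. In the equation for the atom at $x$, every negative term contains that atom as a factor, so the solution remains non negative.

For $\varphi=\1_X$ we have $\Delta_\varphi\le0$ on $X^2$. By (H2), $\kappa\sqrt x-\nu(x)\le\kappa+\sqrt P$ for all $x>0$. Therefore
\[
\frac d{dt}\la f,\sqrt x\ra\le\int dS+\big(\kappa+\sqrt P\big)\la f,\sqrt x\ra .
\]
The solution is thus global, and $\|f_t\|\le\la f_t,\sqrt x\ra$ is bounded on bounded time intervals, uniformly in $\ell$ and $N$.

Let $\varphi\in\TT$ be supported in $[0,N\ell]$. The discretization changes $2\int_0^x\varphi-x\varphi$ by at most $C_\varphi\ell\min(x,1)$. So \eqref{weak} holds, with the discretized source, up to an error $O(\ell)$. In particular the functions $t\mapsto\la f_t,\sqrt x\varphi\ra$ are equicontinuous. Let $\ell\to0$ and $N\ell\to\infty$. By the Arzel\`a--Ascoli theorem and the continuity property stated after \eqref{Qb}, a subsequence converges to a weak solution with initial data $f_0$. This completes the proof of Theorem \ref{T2}.

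If $\kappa=0$, $f_0=0$ and $S=\delta_1$, we may keep $\ell=1$ and only let $N\to\infty$. The limit is a weak solution supported on the integers, as announced in the Introduction.

\begin{thebibliography}{99}

\bibitem{BZ} A. M. Balk, V. E. Zakharov. Stability of weak-turbulence Kolmogorov spectra. {\it Amer. Math. Soc. Transl.} {\bf 182}, 31--81 (1998).

\bibitem{CDG} C. Collot, H. Dietert, P. Germain. Stability and cascades for the Kolmogorov--Zakharov spectrum of wave turbulence. {\it Arch. Ration. Mech. Anal.} {\bf 248} (2024). arXiv:2208.00947.

\bibitem{CE} E. Cort\'es, M. Escobedo. On a system of equations for the normal fluid--condensate interaction in a Bose gas. {\it J. Funct. Anal.} {\bf 278} (2020).

\bibitem{DL} R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. {\it Invent. Math.} {\bf 98}, 511--547 (1989).

\bibitem{Do} L. H. Dogra et al. Universal equation of state for wave turbulence in a quantum gas. {\it Nature} {\bf 620}, 521--524 (2023).

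\bibitem{DNPZ} S. Dyachenko, A. C. Newell, A. Pushkarev, V. E. Zakharov. Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation. {\it Phys. D} {\bf 57}, 96--160 (1992).

\bibitem{Eck} U. Eckern. Relaxation processes in a condensed Bose gas. {\it J. Low Temp. Phys.} {\bf 54}, 333--359 (1984).

\bibitem{E1} M. Escobedo. Classical approximation of a linearized three waves kinetic equation. {\it J. Funct. Anal.} {\bf 282} (2022).

\bibitem{E2} M. Escobedo. On the linearized system of equations for the condensate--normal fluid interaction near the critical temperature. {\it Arch. Ration. Mech. Anal.} {\bf 247} (2023).

\bibitem{E3} M. Escobedo. Local classical solutions of a kinetic equation for three waves interactions in presence of a Dirac measure at the origin. arXiv:2505.00267.

\bibitem{EMV} M. Escobedo, S. Mischler, J. J. L. Vel\'azquez. On the fundamental solution of a linearized Uehling--Uhlenbeck equation. {\it Arch. Ration. Mech. Anal.} {\bf 186}, 309--349 (2007).

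\bibitem{EV} M. Escobedo, J. J. L. Vel\'azquez. On the theory of weak turbulence for the nonlinear Schr\"odinger equation. {\it Mem. Amer. Math. Soc.} {\bf 238}, no. 1124 (2015).

\bibitem{FK} M. Felsinger, M. Kassmann. Local regularity for parabolic nonlocal operators. {\it Comm. Partial Differential Equations} {\bf 38}, 1539--1573 (2013).

\bibitem{F1} M. A. Ferreira, J. Lukkarinen, A. Nota, J. J. L. Vel\'azquez. Stationary non-equilibrium solutions for coagulation systems. {\it Arch. Ration. Mech. Anal.} {\bf 240} (2021).

\bibitem{F2} M. A. Ferreira, J. Lukkarinen, A. Nota, J. J. L. Vel\'azquez. Non-power law constant flux solutions for the Smoluchowski coagulation equation. {\it SIAM J. Math. Anal.} {\bf 56} (2024).

\bibitem{KV} A. H. M. Kierkels, J. J. L. Vel\'azquez. On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schr\"odinger equation. {\it J. Stat. Phys.} {\bf 159}, 668--712 (2015).

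\bibitem{KD} T. R. Kirkpatrick, J. R. Dorfman. Transport in a dilute but condensed nonideal Bose gas: kinetic equations. {\it J. Low Temp. Phys.} {\bf 58}, 301--331 (1985).

\bibitem{Lu} X. Lu. The Boltzmann equation for Bose--Einstein particles: velocity concentration and convergence to equilibrium. {\it J. Stat. Phys.} {\bf 119}, 1027--1067 (2005).

\bibitem{Mo} J. Moser. A Harnack inequality for parabolic differential equations. {\it Comm. Pure Appl. Math.} {\bf 17}, 101--134 (1964).

\bibitem{Si} L. Silvestre. H\"older estimates for solutions of integro-differential equations like the fractional Laplace. {\it Indiana Univ. Math. J.} {\bf 55}, 1155--1174 (2006).

\bibitem{ST} A. Soffer, M.-B. Tran. On the energy cascade of 3-wave kinetic equations: beyond Kolmogorov--Zakharov solutions. {\it Comm. Math. Phys.} {\bf 376} (2020).

\bibitem{Wa} J. Wang. Global stability of the Kolmogorov--Zakharov spectrum for the wave kinetic equation. arXiv:2610.34359.

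\bibitem{ZLF} V. E. Zakharov, V. S. L'vov, G. Falkovich. {\it Kolmogorov Spectra of Turbulence I: Wave Turbulence}. Springer, 1992.

\bibitem{ZKN} Y. Zhu, G. Krstulovic, S. Nazarenko. Turbulence and far-from-equilibrium equation of state of Bogoliubov waves in Bose--Einstein condensates. arXiv:2408.15163.

\end{thebibliography}
\end{document}
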